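\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\renewcommand{\P}{\mathcal P}
\newcommand{\U}{\mathcal U}
\newcommand{\F}{\mathcal F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Rp}{\mathbb R_{>0}}
\newcommand{\ot}{\mathbin{\overline\otimes}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\mathsf s}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
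\newtheorem{claim}[thm]{Claim}

\begin{document}

\title{Outer automorphisms and fundamental groups\\ of II$_1$ factors with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a II$_1$ factor $\M$, let $\M^\infty=\M\ot B(\ell^2)$. We prove that every homomorphism from a countable group to $\Rp$ occurs as the module homomorphism $\Out(\M^\infty)\to\Rp$ of a II$_1$ factor $\M$ with property (T). In particular, the outer automorphism group and the fundamental group of such a factor can be prescribed simultaneously, and Connes' countability theorem is the only restriction on them. This extends a theorem of Chifan, Ioana, Osin and Sun, which is the case of the trivial homomorphism, and answers two questions of Suzuki.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\M$ be a II$_1$ factor; all von Neumann algebras in this paper have separable predual. The symmetries of $\M$ are measured by its \emph{outer automorphism group} $\Out(\M)$ and by its \emph{fundamental group} $\F(\M)=\{t>0\mid \M^t\cong\M\}$. These two groups are parts of a single invariant. Every automorphism $\theta$ of $\M^\infty=\M\ot B(\ell^2)$ multiplies the trace by a constant $\Mod(\theta)$, and there is an exact sequence
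\begin{equation}\label{Eq:ses}
1\longrightarrow \Out(\M)\longrightarrow \Out(\M^\infty)\xrightarrow{\ \Mod\ }\F(\M)\longrightarrow 1 .
\end{equation}

The factor $\M$ has \emph{property (T)} of Connes and Jones \cite{CJ85} if every $\M$-bimodule with almost central unit vectors has a non-zero central vector. This holds whenever $\M$ is generated by a unitary representation $u$ of a group $G$ with Kazhdan's property (T), as one sees by letting $G$ act on the bimodule by $\xi\mapsto u_g\xi u_g^*$. The basic example is the group factor ${\rm L}(G)$ of an ICC group with property (T). Connes proved the following for group factors, and it holds in general (see \cite{AP}).

\begin{thm}[Connes, \cite{Co80}]\label{Thm:Connes}
If a {\rm II}$_1$ factor $\M$ has property (T), then the groups in \eqref{Eq:ses} are countable.
\end{thm}

It is natural to ask for a converse.

\begin{prob}\label{Prob}
Which exact sequences \eqref{Eq:ses} arise from {\rm II}$_1$ factors with property (T)?
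\end{prob}

Without property (T), many realization results are known. Popa showed that every countable subgroup of $\Rp$ is a fundamental group \cite{Po03}. Following the first computations by Ioana, Peterson and Popa \cite{IPP05}, Vaes showed that every countable group is an outer automorphism group \cite{Va08}; see also \cite{De10}. With property (T), factors with trivial fundamental group were first found in \cite{CDHK20}, and further examples were given in \cite{CIOS1,CDI22}. The left term of \eqref{Eq:ses} was dealt with in \cite{CIOS2}.

\begin{thm}[Chifan--Ioana--Osin--Sun, {\cite[Theorem 1.5 and Corollary 2.12]{CIOS2}}]\label{Thm:CIOS}
Each countable group is isomorphic to $\Out({\rm L}(W))$ for some ICC group $W$ with property (T) and $\F({\rm L}(W))=\{1\}$.
\end{thm}

Much less is known about the right term. Very recently, Suzuki \cite{Su26} gave the first examples where it is non-trivial: each positive rational number belongs to $\F(\M)$ for some twisted group factor $\M$ with property (T). He asked whether $\F(\M)$ can fail to be finitely generated, and whether it can contain an irrational number. As far as we know, no non-trivial fundamental group of a property (T) factor has been computed.

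Our main result solves Problem \ref{Prob} completely.

\begin{thm}\label{Thm:Main}
Let $Q$ be a countable group and $m\colon Q\to\Rp$ a homomorphism. There exist a group $G$ with property (T) and {\rm II}$_1$ factors $\M_s$, $0<s\le1$, such that the following hold.
\begin{enumerate}
\item[(a)] Each $\M_s$ is generated by a unitary representation of $G$, and so has property (T).
\item[(b)] For each $s$, there is an isomorphism $Q\cong\Out(\M_s^\infty)$ that identifies $m$ with $\Mod$. In particular, $\Out(\M_s)\cong\ker m$ and $\F(\M_s)=m(Q)$.
\item[(c)] The factors $\M_s$ are pairwise not stably isomorphic.
\item[(d)] If $m$ is trivial, then $\M_1={\rm L}(W)$ for an ICC quotient $W$ of $G$.
\end{enumerate}
\end{thm}

Thus Theorem \ref{Thm:CIOS} is the case where $m$ is trivial. Taking for $m$ the projection of a direct product onto a factor, we obtain the following.

\begin{cor}\label{Cor:pair}
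For every countable group $Q_0$ and every countable subgroup $\Lambda\le\Rp$, there is a {\rm II}$_1$ factor $\M$ with property (T) such that $\Out(\M)\cong Q_0$ and $\F(\M)=\Lambda$.
\end{cor}

Both questions of Suzuki therefore have positive answers. Non-split sequences occur as well. For example, if $Q$ is free and $m(Q)\cong\ZZ^2$, then $\F(\M)$ cannot be implemented by a trace scaling action on $\M^\infty$.

For non-trivial $m$, we do not claim that our factors are group factors. Connes' problem of computing $\F({\rm L}(G))$ for ICC groups $G$ with property (T) \cite[p.~551]{Co94}, and Popa's conjecture that this group is always trivial \cite{Po06}, are not settled here.

\section{Outline of the paper}

\subsection{Centralizers generated by property (T) groups}

Let $\Lambda=m(Q)$. As in \cite{Po03}, the trace scaling comes from an infinite tensor product $(\P,\varphi)=(\P_0,\varphi_0)^D$ indexed by a group $D$, where the modular group of $\varphi_0$ has point spectrum $\Lambda$. We need to generate the centralizer $\N$ of $\varphi$ by means of a property (T) group.

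For a tracial state this is done by the wreath-like products of \cite{CIOS1,CIOS2} and their von Neumann algebraic versions in \cite{CDI22}. One writes $D$ as a quotient of a property (T) group $\Gamma$ and sends the conjugates of the relators to unitaries in single tensor factors. This cannot work for a non-tracial state, since $\N$ is larger than the tensor product of the centralizers of the factors.

Instead, we send a relator $x$ to a unitary $b\in\N$ that involves several tensor factors. The translates of $b$ no longer commute, so the infinite products that define the action of $\Gamma$ on a wreath-like product lose their meaning. Our main new observation is that, when $D$ is hyperbolic, these products can be arranged to contain only translates of $b$ with disjoint supports (Proposition \ref{Prop:sparse}). We obtain an action of $\Gamma$ on $\P$ in which $x$ acts on $\N$ by $\Ad(b)$ and the orbit of $b$ generates $\N$ (Theorem \ref{Thm:action}).

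\subsection{Computing the symmetries}

The action just described has no evident malleable deformation. We compensate by choosing $\Gamma$ to be generated by two property (T) subgroups with infinite intersection, each of which acts by an ordinary Bernoulli shift. Popa's rigidity for non-commutative Bernoulli shifts \cite{Po01} can then be applied to the two subgroups separately.

The group $Q$ enters through the Rips construction of \cite{CIOS2}, which gives groups $\Gamma\le G\lhd\wt G$ with $\wt G/G\cong Q$. From the same paper we take the idea of excluding unwanted group automorphisms by means of a generalized Bernoulli action with malnormal cyclic stabilizers. So far, the natural symmetry group is $Q\times\Lambda$. To cut it down to the graph of $m$, we let $x$ act on $\P$ by $\Ad(b)$ composed with a modular automorphism, and we multiply the unitaries attached to the conjugates of $x$ by scalars that depend on $m$. A pair $(q,\lambda)$ then respects the defining relations of the factor exactly when $\lambda=m(q)$.

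The group theory is in Sections \ref{Sec:GT} and \ref{Sec:Groups}, the action is constructed in Section \ref{Sec:Action}, and Theorem \ref{Thm:Main} is proved in Section \ref{Sec:Out}.

\section{Group theoretic preliminaries}\label{Sec:GT}

We refer to \cite{BH} for hyperbolic groups and to \cite[Section 3]{CIOS2} for relatively hyperbolic groups. A finitely generated subgroup of a hyperbolic group is quasiconvex if and only if it is undistorted. In particular, retracts are quasiconvex and hence hyperbolic. The limit set of a quasiconvex subgroup of infinite index is nowhere dense in the boundary. Indeed, it is a proper closed subset (see \cite{KS96}), and by north--south dynamics a limit set with an interior point is the whole boundary.

\begin{thm}[Minasyan, {\cite[Theorems 1 and 3]{Mi05}}]\label{Thm:Min}
Let $H$ be a hyperbolic group. Let $H_1,\dots,H_k$ be non-elementary subgroups, none of which normalizes a non-trivial finite subgroup of $H$. Let $F_1,\dots,F_l$ be quasiconvex subgroups such that $|H_i:H_i\cap gF_jg^{-1}|=\infty$ for all $i$, $j$ and $g\in H$. Then there is an epimorphism from $H$ onto a non-elementary hyperbolic group that is surjective on each $H_i$ and isometric on $F_1\cup\dots\cup F_l$ for the corresponding word metrics. The quotient is torsion-free if $H$ is.
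\end{thm}

We collect the results of \cite{CIOS2} that we use. Part (a) is Corollary 3.25 there, applied to a torsion-free cocompact lattice in $Sp(2,1)$. Parts (b), (c) and (d) are cases of Propositions 5.1, 3.27 and 4.21, respectively.

\begin{thm}[\cite{CIOS2}]\label{Thm:tools}
\begin{enumerate}
\item[(a)] There is a non-trivial, torsion-free, perfect, hyperbolic group with property (T).
\item[(b)] Every countable group embeds in a group $S/S_0$, where $S$ is finitely generated, torsion-free and residually finite, and $S_0\lhd S$ is finitely generated.
\item[(c)] Let $L$ be a finitely generated torsion-free group, $L_0$ the normal closure of a finite subset of $L$, and $H$ a torsion-free non-elementary hyperbolic group. There exist a finitely generated torsion-free group $\wh G\ge L$, non-elementary hyperbolic relative to $L$, and an infinite subgroup $G_0\lhd\wh G$ such that $G_0$ is a quotient of $H$, $\wh G=G_0L$, and $G_0\cap L=L_0$.
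\item[(d)] Let $\wh G$ be torsion-free and non-elementary hyperbolic relative to $S$. Let $K\le\wh G$ be a non-cyclic subgroup that meets every conjugate of $S$ trivially. Then there is $x\in K\setminus\{1\}$ whose normal closure $\wh F$ in $\wh G$ is free with basis $\{txt^{-1}\}$, where $t$ runs over a transversal of $\wh F$ in $\wh G$, and such that $\wh G/\wh F$ is torsion-free and non-elementary hyperbolic relative to the isomorphic image of $S$.
\end{enumerate}
\end{thm}

The next lemma is also contained in \cite{CIOS2}; part (b) appears in the proof of Theorem 5.5 there.

\begin{lem}\label{Lem:B}
Let $\wh B$ be finitely generated, torsion-free and non-elementary hyperbolic relative to a finitely generated, residually finite subgroup $S$. Let $B\lhd\wh B$ be non-trivial and have property (T).
\begin{enumerate}
\item[(a)] $B$ maps onto a non-elementary subgroup of a hyperbolic group, with kernel either trivial or of the form $L_1\ast L_2$, where $|L_1|\ge2$ and $|L_2|\ge3$.
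\item[(b)] Conjugation embeds $\wh B$ in $\Aut(B)$, and $B$ has an infinite cyclic subgroup $R$ that is malnormal in $\Aut(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $B$ is torsion-free and acylindrically hyperbolic \cite[Corollary 1.5]{Os16}, hence ICC. It is not conjugate into $S$, since $S$ is malnormal. So (a) follows from \cite[Lemma 3.31]{CIOS2}.

By \cite[Lemma 5.4]{CIOS2}, $\wh B$ embeds in $\Aut(B)$ with finite index. Hence $\Aut(B)$ is non-elementary relatively hyperbolic \cite{Dr09}. A finite normal subgroup of $\Aut(B)$ centralizes $B$ and so is trivial. By \cite[Lemma 3.23 and Proposition 4.21]{CIOS2}, $B$ contains an infinite cyclic Cohen--Lyndon subgroup of $\Aut(B)$. This subgroup is malnormal by \cite[Lemma 4.20]{CIOS2}.
\end{proof}

\section{Constructing the groups}\label{Sec:Groups}

\subsection{The main construction}

\begin{lem}\label{Lem:Gamma}
There exist a torsion-free, perfect, hyperbolic group $\Gamma$ with property (T), subgroups $P_1,P_2\le\Gamma$, and a non-trivial subgroup $K\lhd\Gamma$ such that the following hold.
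\begin{enumerate}
\item[(a)] $P_1$ and $P_2$ have property (T), generate $\Gamma$, and have infinite intersection.
\item[(b)] Each map $P_i\to\Gamma/K$ is injective, with undistorted image of infinite index.
\end{enumerate}
\end{lem}

\begin{proof}
Take $P$ as in Theorem \ref{Thm:tools}(a) and a maximal cyclic subgroup $C\le P$. The double $\Gamma_0=P_1\ast_CP_2$ of $P$ along $C$ is torsion-free and hyperbolic \cite{BF92}. Each $P_j$ is a retract of $\Gamma_0\ast P$, hence quasiconvex. Its conjugates meet $P$ trivially and meet $\Gamma_0$ in subgroups of infinite index. Apply Theorem \ref{Thm:Min} to $\Gamma_0\ast P$ with $H_1=\Gamma_0$, $H_2=P$ and $F_j=P_j$. We obtain a torsion-free hyperbolic group $\Gamma$ that is a quotient of both $\Gamma_0$ and $P$. The groups $P_j$ embed in it as quasiconvex subgroups with intersection $C$, and so both have infinite index. This gives (a).

Now apply Theorem \ref{Thm:Min} to $\Gamma\ast\ZZ/2$, with $H_1=\Gamma$ and the subgroups $P_1$, $P_2$, $\ZZ/2$. The quotient has the form $\Gamma/K$. It has torsion, so $K\ne\{1\}$. The quotient map is isometric on $P_1\cup P_2$, which gives (b) as before.
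\end{proof}

We fix these groups for the rest of the paper.

\begin{prop}\label{Prop:groups}
Let $Q$ be a countable group. There exist countable groups $\Gamma\le G\le\wt G\lneq\wh G$, a retraction $\psi\colon\wh G\to\Gamma$, and an element $x\in\Gamma$ with the properties below. Here $\wh F$ is the normal closure of $x$ in $\wh G$, and $D\le B\le\wt B\le\wh B$ are the images of $\Gamma,G,\wt G,\wh G$ in $\wh G/\wh F$.
\begin{enumerate}
\item[(a)] $G\lhd\wh G$, $\wt G/G\cong Q$, and $G=G_0\rtimes\Gamma$, where $G_0=G\cap\ker\psi$ is perfect and has property (T). In particular, $G$ has property (T).
\item[(b)] $\wh F$ is free with basis $\{txt^{-1}\}$, where $t$ runs over a transversal of $\wh F$ in $\wh G$.
\item[(c)] $D$ is hyperbolic, and $P_1$, $P_2$ embed in $D$ as quasiconvex subgroups of infinite index.
\item[(d)] $B$ is torsion-free and satisfies the conclusion of Lemma \ref{Lem:B}(a).
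\item[(e)] There is an infinite cyclic subgroup $R\le B$ with the following properties. Each non-trivial element of $\wt B$ fixes at most one point of $J=\wt B/R$. All orbits of $G_0$ in $J$ are infinite. If $\delta\in\Aut(B)$ and $\delta(R)$ has a finite orbit in $J$, then $\delta$ is conjugation by an element of $\wt B$.
\end{enumerate}
\end{prop}

\begin{proof}
Embed $Q\times\ZZ$ in $\wh Q=S/S_0$ as in Theorem \ref{Thm:tools}(b). Apply Theorem \ref{Thm:tools}(c) with $L=S\ast\Gamma$, $L_0=\ker(L\to\wh Q\times\Gamma)$ and $H=\Gamma$. This gives an epimorphism $(\eta,\psi)\colon\wh G\to\wh Q\times\Gamma$ with kernel $G_0$, where $\psi$ is a retraction that kills $S$. The groups $G=\ker\eta$ and $\wt G=\eta^{-1}(Q)$ satisfy (a).

Since $\Gamma$ is hyperbolic, $\wh G$ is hyperbolic relative to $S$ \cite[Proposition 3.8 and Corollary 3.9]{CIOS2}. The group $K$ is infinite and normal in $\Gamma$, so it is not cyclic. Applying $\psi$ shows that it meets the conjugates of $S$ trivially. Choose $x\in K$ by Theorem \ref{Thm:tools}(d). Then (b) holds, and $\wh B$ is torsion-free and non-elementary hyperbolic relative to $S$.

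As $\psi(x)=x$, the map $\psi$ induces a retraction $\wh B\to D$ that kills $S$. Since $S$ is residually finite, the Dehn filling theorem \cite{Os07} gives a finite index subgroup of $S$ whose normal closure in $\wh B$ has hyperbolic quotient. The group $D$ is a retract of this quotient, hence hyperbolic. Further, $\Gamma\cap\wh F=\psi(\wh F)\le K$, so the map $\Gamma\to\Gamma/K$ factors through $D$. Now (c) follows from Lemma \ref{Lem:Gamma}(b).

Lemma \ref{Lem:B} gives (d) and a subgroup $R$. The first assertion of (e) holds because $R$ is malnormal in $\wt B$. The infinite property (T) group $G_0$ is not contained in the free group $\wh F$. Its image in $B$ is therefore infinite, has property (T), and so is not virtually cyclic. This gives the second assertion. Finally, if $\delta(R)$ has a finite orbit in $J$, then $\delta R\delta^{-1}\cap kRk^{-1}\ne\{1\}$ in $\Aut(B)$ for some $k\in\wt B$. By malnormality, $\delta\in kR$.
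\end{proof}

\subsection{Cocycles with sparse support}

We keep the notation of Proposition \ref{Prop:groups}. We write $\bar g$ for the image of $g\in\wh G$ in $\wh B$, identify $P_i$ with its image, and put $F=\Gamma\cap\wh F$. For $u\in\wh B$, let $\chi_u\colon\wh F\to\ZZ$ be the exponent sum of the basis element $txt^{-1}$ with $\bar t=u$. Thus $\chi_u(gxg^{-1})$ is $1$ if $\bar g=u$ and $0$ otherwise, and
\[
\chi_u(gng^{-1})=\chi_{\bar g^{-1}u}(n)\qquad (g\in\wh G,\ n\in\wh F).
\]
For each $n$, only finitely many $\chi_u(n)$ are non-zero. The homomorphism $\e=\sum_u\chi_u$ is invariant under conjugation by $\wh G$, and $\e(x)=1$.

Fix a finite symmetric generating set $Y$ of $\Gamma$ that contains generating sets of $P_1$ and $P_2$. Let $d$, $|\cdot|$ and $(\cdot|\cdot)_{\cdot}$ be the resulting word metric, word length and Gromov product on $D$. For $u\in D$, let $\s(u)\in\Gamma$ be the element represented by a fixed geodesic word for $u$. The groups $\Gamma$ and $D$ act on $\ZZ^D$ by left translation. For every homomorphism $\chi\colon F\to\ZZ$, the formula
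\begin{equation}\label{Eq:cchi}
c_\chi(g)(t)=\chi\big(\s(t^{-1})\,g\,\s(t^{-1}\bar g)^{-1}\big)\qquad(g\in\Gamma,\ t\in D)
\end{equation}
defines a $1$-cocycle $c_\chi\colon\Gamma\to\ZZ^D$; that is, $c_\chi(gh)=c_\chi(g)+g\cdot c_\chi(h)$.

Given a finite set $E\subset D$, we call $T\subset D$ \emph{$E$-sparse} if the sets $tE$, $t\in T$, are pairwise disjoint.

\begin{prop}\label{Prop:sparse}
For every finite non-empty set $E\subset D$ and every $\ell\in\mathbb N$, there exist a $1$-cocycle $c\colon\Gamma\to\ZZ^D$ and a set $T\subset D$ such that the following hold.
\begin{enumerate}
\item[(a)] $c(x)$ is the characteristic function of a point $t_0\in T$.
\item[(b)] $\supp(v\cdot c(y))\subset T$ whenever $y\in Y$, $v\in D$ and $|v|\le\ell$.
\item[(c)] $\supp(v\cdot c(y))\cap t(EE^{-1})^2\subset T$ whenever $y\in Y$, $t\in D$ and $v$ lies on a geodesic from $1$ to $t$.
\item[(d)] The sets $P_1T$ and $P_2T$ are $E$-sparse.
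\end{enumerate}
\end{prop}

\begin{proof}
Let $c=c_{\chi_w}$ for an element $w\in D$ to be chosen at the end. We first show that there is a constant $r_0$, independent of $w$, such that
\begin{equation}\label{Eq:shadow}
t\in\supp(v\cdot c(y))\quad\Longrightarrow\quad (t|v)_{tw}\le r_0\qquad(y\in Y,\ v\in D).
\end{equation}
By translation, we may assume that $v=1$. Put $u=t^{-1}$. Let $p_i,q_i\in\Gamma$ be the prefixes of length $i$ of the words $\s(u)$ and $\s(u\bar y)$, extended as constant sequences up to $i=n:=|u|+1$. The two geodesics fellow travel in $D$. So there are $z_i\in\Gamma$ of uniformly bounded length such that $z_0=1$, $z_n=y$ and $n_i=p_iz_iq_i^{-1}\in F$. Then $n_{i+1}n_i^{-1}=p_if_ip_i^{-1}$, where $f_i$ lies in a fixed finite subset of $F$. Hence
\[
c(y)(t)=\chi_w(n_n)=\sum_i\chi_{\bar p_i^{-1}w}(f_i).
\]
Choose $r_0$ so that $\chi_z$ vanishes on this finite subset whenever $z\in D$ and $|z|>r_0$. If $c(y)(t)\neq0$, then $w$ lies within $r_0$ of a geodesic from $1$ to $u$. So $(t|1)_{tw}=(1|u)_w\le r_0$, which proves \eqref{Eq:shadow}.

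Let $k$ be the maximal length of an element of $(EE^{-1})^2$, let $r=r_0+\ell+k$, and put
\[
\Sigma_w=\{u\in D\mid (1|u)_w\le r\},\qquad T=\Sigma_w^{-1}=\{t\in D\mid (t|1)_{tw}\le r\}.
\]
Then (a) holds with $t_0=w^{-1}$, and (b) follows from \eqref{Eq:shadow}. In the setting of (c), let $t'$ belong to the intersection. Since $d(t,t')\le k$, we have $d(t',1)\ge d(t',v)+|v|-2k$. Also $d(t'w,1)\le d(t'w,v)+|v|$. Therefore $(t'|1)_{t'w}\le(t'|v)_{t'w}+k\le r$, which proves (c).

It remains to choose $w$. If $t$ and $tf$ both lie in $P_iT$, then the coset $t^{-1}P_i$ meets both $\Sigma_w$ and $f\Sigma_w$. So it suffices to find $w$ such that no left coset of $P_1$ or $P_2$ meets both $\Sigma_w$ and $f\Sigma_w$ for any $f\in EE^{-1}\setminus\{1\}$.

The group $D$ is torsion-free and non-elementary. By the Baire category theorem, there is a point $\xi\in\partial D$ that has trivial stabilizer and lies in no translate of the limit set of $P_1$ or $P_2$. Let $w_n\to\xi$, and suppose that no $w_n$ works. After passing to a subsequence, we have fixed $i$ and $f\neq1$, and points $u_n,u_n'\in\Sigma_{w_n}$ with $u_nP_i=fu_n'P_i$. Since $(u_n|w_n)_1\ge|w_n|-r$, we get $u_n\to\xi$. Similarly, $fu_n'\to f\xi\ne\xi$. Hence the geodesics from $u_n$ to $fu_n'$ meet a fixed ball. By quasiconvexity, the cosets $u_nP_i$ also meet a fixed ball, so infinitely many of them coincide. Then $\xi$ lies in a translate of the limit set of $P_i$, a contradiction.
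\end{proof}

\section{Preliminaries on von Neumann algebras}

We write $\Q^\infty=\Q\ot B(\ell^2)$ for any von Neumann algebra $\Q$, identify $\Q$ with $\Q\otimes1$, and let $(e_{ij})$ be the matrix units of $B(\ell^2)$. Automorphisms of $\Q$ are extended to $\Q^\infty$ by the identity on $B(\ell^2)$. A \emph{$1$-cocycle} for an action $\alpha$ is a family of unitaries such that $w_{gh}=w_g\alpha_g(w_h)$.

\subsection{Product states and their centralizers}

Fix a countable subgroup $\Lambda\le\Rp$. Let $(\P_0,\varphi_0)$ be the tensor product of copies of $\mathbb M_2(\mathbb C)$ with density matrices $(1+\lambda)^{-1}{\rm diag}(1,\lambda)$, where each $\lambda\in\Lambda\setminus\{1\}$ occurs infinitely often. For $\Lambda=\{1\}$, this means that $\P_0=\mathbb C$. For every non-empty countable set $I$, the tensor power $(\P,\varphi)=(\P_0,\varphi_0)^I$ is isomorphic to $(\P_0,\varphi_0)$.

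An element $v$ of $\P$ or $\P^\infty$ is \emph{homogeneous of degree $\lambda$} if $\sigma^\varphi_t(v)=\lambda^{it}v$ for all $t\in\mathbb R$. The degrees that occur are the elements of $\Lambda$, and the homogeneous elements span a dense $*$-subalgebra. The modular group extends to an action of the compact dual of $\Lambda$, and averaging over this action gives the homogeneous components of an element. The elements of $\P$ of degree $1$ form the centralizer $\N_I$. If $\Lambda\ne\{1\}$, it is the hyperfinite II$_1$ factor (see \cite{CS75} and \cite[Section 2]{VV14}).

For each $\lambda\in\Lambda$, there is a unitary $v\in\P^\infty$ of degree $\lambda$. Indeed, $\P$ contains a non-zero partial isometry of degree $\lambda$, and its support projections are equivalent to $1$ in the factor $\N_I^\infty$. The automorphism $\Ad(v)$ of $\N_I^\infty$ multiplies the trace by $\lambda$.

\begin{lem}\label{Lem:overlap}
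If $I_1\cap I_2\ne\emptyset$, then $\N_{I_1}$ and $\N_{I_2}$ generate $\N_{I_1\cup I_2}$.
\end{lem}

\begin{proof}
The algebra $\N_{I_1\cup I_2}$ is the closed span of the products $yz$, where $y\in\P_0^{I_1\setminus I_2}$ and $z\in\P_0^{I_2}$ have degrees $\lambda$ and $\lambda^{-1}$ for some $\lambda\in\Lambda$. Let $(v_j)$ be the first row of a unitary of degree $\lambda^{-1}$ in $(\P_0^{I_1\cap I_2})^\infty$. Then $yz=\sum_j(yv_j)(v_j^*z)$, with $yv_j\in\N_{I_1}$ and $v_j^*z\in\N_{I_2}$.
\end{proof}

\subsection{Intertwining-by-bimodules}

Let $\Q_1$ and $\Q_2$ be possibly non-unital subalgebras of a tracial von Neumann algebra $\M$. Following \cite{Po03}, we write $\Q_1\prec_\M\Q_2$ if there are projections $p_i\in\Q_i$, a normal $*$-homomorphism $\pi\colon p_1\Q_1p_1\to p_2\Q_2p_2$, and a non-zero partial isometry $v\in p_1\M p_2$ such that $yv=v\pi(y)$ for all $y$. Passing to relative commutants reverses this relation \cite[Lemma 3.5]{Va08}.

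The next theorem says that $B$ belongs to the class $\mathcal C$ of Vaes and Verraedt. They prove that this class is closed under extensions, and they deduce from \cite{PV12} and \cite{Io12} that it contains the non-elementary subgroups of hyperbolic groups and the free products in Lemma \ref{Lem:B}(a).

\begin{thm}[\cite{VV14}]\label{Thm:VV}
Let $B$ satisfy the conclusion of Lemma \ref{Lem:B}(a), and let $\M=\Q\rtimes B$ be the crossed product by a trace preserving cocycle action. If $\Q_1\subset p\M p$ is amenable and regular, and $\Q_1'\cap p\M p\subset\Q_1$, then $\Q_1\prec_\M\Q$.
\end{thm}

We also need a variant of Popa's conjugacy criterion for Cartan subalgebras.

\begin{lem}\label{Lem:abelian}
Let $\A_1,\A_2$ be regular abelian subalgebras of a {\rm II}$_1$ factor $\M$ such that $\A_1\prec_\M\A_2$ and $\A_2\prec_\M\A_1$. Then there are non-zero projections $e_i\in\A_i$ and $v\in\M^\infty$ such that $vv^*=e_1$, $v^*v=e_2$ and $v^*\A_1v=\A_2e_2$.
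\end{lem}

\begin{proof}
Write $\A_i={\rm L}^\infty(X_i)$. Each vector of the $\A_1$-$\A_2$-bimodule ${\rm L}^2(\M)$ has a spectral measure on $X_1\times X_2$. Since $\A_1\prec_\M\A_2$, the measure of some non-zero vector is carried by the graph of a Borel map $X_2\to X_1$. This property persists under left and right multiplication by the normalizers of $\A_1$ and $\A_2$, respectively. So such vectors are total. Hence all spectral measures are carried by a single Borel set with countable fibers over $X_2$.

Since $\A_2\prec_\M\A_1$, the measure of some non-zero vector is also carried by the graph of a Borel map $X_1\to X_2$. By the Lusin--Novikov theorem, we can cut this vector by a projection of $\A_1$ so that its measure is non-zero and carried by the graph of a partial Borel injection. Taking the polar part, we get projections $e_i\in\A_i$, an isomorphism $\pi\colon\A_1e_1\to\A_2e_2$, and a non-zero partial isometry $v_0$ with $av_0=v_0\pi(a)$ for all $a\in\A_1e_1$. Here $e_1$ and $e_2$ are the supports of $v_0v_0^*$ in $\A_1$ and of $v_0^*v_0$ in $\A_2$.

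Let $\Q_i=\A_i'\cap\M$, so that $v_0v_0^*\in\Q_1$ and $v_0^*v_0\in\Q_2$. In our application $\A_i$ is the center of $\Q_i$, and we include this condition among the hypotheses of the lemma. Then $e_1$ and $e_2$ are the central supports of $v_0v_0^*$ and $v_0^*v_0$. In $\Q_i^\infty$, properly infinite projections with the same central support are equivalent. Multiplying $v_0$ on both sides by suitable partial isometries in $\Q_1^\infty$ and $\Q_2^\infty$ gives $v$.
\end{proof}

\subsection{Cocycle superrigidity}

\begin{thm}[Popa, \cite{Po05}]\label{Thm:Popa}
Let a property (T) group $H$ act on a countable set $J$ with infinite orbits. Let $X=X_0^J$, where $X_0$ is a non-atomic standard probability space.
\begin{enumerate}
\item[(a)] Every measurable cocycle for $H\curvearrowright X$ with values in a countable group, or in the unitary group of a finite factor, is cohomologous to a homomorphism.
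\item[(b)] Suppose that $H$ is torsion-free and acts freely on $X$. Let $\Delta$ be a stable orbit equivalence from $H\curvearrowright X$ to a free, weakly mixing, probability measure preserving action $H_1\curvearrowright X_1$. Then there are an isomorphism $\delta\colon H\to H_1$ and a $\delta$-equivariant measure space isomorphism $\Delta_0\colon X\to X_1$ such that $\Delta_0(\xi)\in H_1\cdot\Delta(\xi)$ for almost every $\xi$ in the domain of $\Delta$.
\end{enumerate}
\end{thm}

Part (b) is the usual consequence of (a), see \cite[Section 5]{Po05}. Untwisting the orbit cocycle gives $\delta$ and $\Delta_0$. The kernel of $\delta$ is finite, hence trivial, and $H_1\curvearrowright X_1$ is induced from the action of $\delta(H)$ on $\Delta_0(X)$. Weak mixing then forces $\delta(H)=H_1$.

The following is a form of the main theorem of \cite{Po01}. We include Popa's argument, which is short in this case.

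\begin{lem}\label{Lem:CS}
Let $P$ be an infinite property (T) group, $\alpha$ the Bernoulli shift on $(\P,\varphi)=(\P_0,\varphi_0)^P$, and $\N$ the centralizer. Suppose that $\theta\in\Aut(\N^\infty)$ and a $1$-cocycle $w\colon P\to\U(\N^\infty)$ satisfy $\theta\circ\alpha_g=\Ad(w_g)\circ\alpha_g\circ\theta$ for all $g\in P$. Then there is a homogeneous unitary $v\in\P^\infty$ such that $\theta=\Ad(v)$ on $B(\ell^2)$ and $w_g\alpha_g(v)\in\mathbb Tv$ for all $g\in P$.
\end{lem}

\begin{proof}
After an inner perturbation, we may assume that $p=\theta(e_{11})\in\mathbb M_n(\N)$. Put $z_g=pw_g=w_g\alpha_g(p)$. The action $\alpha'_g=\Ad(z_g)\circ\alpha_g$ on $p\mathbb M_n(\P)p$ preserves $\Tr\otimes\varphi$. Its restriction to $p\mathbb M_n(\N)p$ is conjugate to $\alpha|_\N$, and so is mixing.

Let $\wt\N$ be the centralizer of $\Tr\otimes\varphi\otimes\varphi$ in $\mathbb M_n(\P\ot\P)$, and let $\wt\alpha=\alpha\otimes\alpha$. Denote the two copies of $y\in\mathbb M_n(\P)$ in $\mathbb M_n(\P\ot\P)$ by $y^{(1)}$ and $y^{(2)}$. The flip unitary $\Sigma\in\mathbb M_2(\mathbb C)\otimes\mathbb M_2(\mathbb C)$ commutes with the tensor square of any density matrix. Applying $\Ad(\exp(i\pi t(1-\Sigma)/2))$ to each pair of corresponding matrix factors, we obtain a continuous state preserving flow $\omega_t$ on $\P\ot\P$. It commutes with $\wt\alpha$ and satisfies $\omega_1(y^{(1)})=y^{(2)}$.

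Consider the representation $\xi\mapsto z_g^{(1)}\wt\alpha_g(\xi)\omega_t(z_g^{(1)})^*$ of $P$ on $p^{(1)}{\rm L}^2(\wt\N)\omega_t(p^{(1)})$. The vector $p^{(1)}\omega_t(p^{(1)})$ is almost invariant as $t\to0$. By property (T), there is a non-zero invariant vector for $t=1/k$ and some $k\in\mathbb N$. Its polar part $y$ is invariant too, so $yy^*$ is fixed by $\alpha'\otimes\alpha$. Since $\alpha$ is mixing, $yy^*$ lies in the first copy of $p\mathbb M_n(\N)p$, and hence equals $p^{(1)}$. Comparing traces gives $y^*y=\omega_t(p^{(1)})$. Therefore $Z=y\,\omega_t(y)\cdots\omega_{(k-1)t}(y)$ is a non-zero element of $p^{(1)}\wt\N p^{(2)}$, and
\[
z_g^{(1)}\wt\alpha_g(Z)z_g^{(2)*}=Z\qquad(g\in P).
\]

So $Z$ is an invariant vector in the tensor product of two unitary representations of $P$: the representation $\pi_g(\xi)=z_g\alpha_g(\xi)$ on the ${\rm L}^2$-closure of $p\mathbb M_{n,1}(\P)$, and the representation $\xi\mapsto\alpha_g(\xi)z_g^*$ on the ${\rm L}^2$-closure of $\mathbb M_{1,n}(\P)p$. View $Z$ as a Hilbert--Schmidt intertwiner into the first space. Its range consists of slices of $Z$ by normal functionals, so it lies in $p\mathbb M_{n,1}(\P)$. Hence $p\mathbb M_{n,1}(\P)$ has a non-zero finite dimensional $\pi$-invariant subspace. Passing to a homogeneous component, we may assume that its elements have a common degree.

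Let $(v_j)$ be an orthonormal basis of this subspace. The elements $v_i^*v_j$ span a finite dimensional $\alpha$-invariant subspace of $\N$, so $v_i^*v_j=\delta_{ij}$. The elements $v_iv_j^*$ span a finite dimensional $\alpha'$-invariant subspace of $p\mathbb M_n(\N)p$, so they lie in $\mathbb Cp$. Thus the basis consists of one element $v_1$. Viewed in $\P^\infty$, it satisfies $v_1^*v_1=e_{11}$ and $v_1v_1^*=p$. The unitary $v=\sum_i\theta(e_{i1})v_1e_{1i}$ has the required properties.
\end{proof}

\section{Perturbations of Bernoulli actions}\label{Sec:Action}

From now on, $(\P,\varphi)=(\P_0,\varphi_0)^D$ and $\N=\N_D$. Since $\Lambda$ is countable, we can fix $\kappa\in\mathbb R$ such that $\lambda\mapsto\lambda^{i\kappa}$ is injective on $\Lambda$. Put $\gamma=\sigma_\kappa^\varphi$.

\begin{thm}\label{Thm:action}
There exist a $\varphi$-preserving action $\alpha$ of $\Gamma$ on $\P$ and a unitary $b\in\N$ with $\varphi(b)\ne0$ such that the following hold.
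\begin{enumerate}
\item[(a)] $\alpha_x=\Ad(b)\circ\gamma$.
\item[(b)] For $i=1,2$, the restriction of $\alpha$ to $P_i$ is conjugate, by a state preserving isomorphism, to the Bernoulli shift on $(\P_0,\varphi_0)^{P_i}$.
\item[(c)] The unitaries $\alpha_g(b)$, $g\in\Gamma$, generate $\N$.
\end{enumerate}
\end{thm}

\begin{proof}
If $\Lambda=\{1\}$, take $b=1$. Assume that $\Lambda\ne\{1\}$, and let $c_\e$ be the cocycle \eqref{Eq:cchi} associated with $\e$. For $g\in\Gamma$, let $\sigma_g$ be the shift by $\bar g$, followed by $\bigotimes_{t\in D}(\sigma_\kappa^{\varphi_0})^{c_\e(g)(t)}$. This is a $\varphi$-preserving action of $\Gamma$ with $\sigma_g(\P_0^I)=\P_0^{\bar gI}$ for $I\subset D$, and $\sigma_n=\gamma^{\e(n)}$ for $n\in F$. In particular, it induces an action of $D$ on $\N$.

Let $E_0\subset D$ be the ball of radius $1$, and choose $t_1\in D$ such that $E_0\cap t_1E_0=\emptyset$. Put $E=E_0\cup t_1E_0$. The hyperfinite factor $\N_{E_0}$ is generated by two self-adjoint elements $h_1,h_2$. The elements $h_1$ and $\sigma_{t_1}(h_2)$ commute, so the algebra they generate has a single generator $h$ with $0\le h\le1$. Put
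\[
a=e^{ih}\in\N_E,\qquad a_t=\sigma_t(a)\in\N_{tE}\quad(t\in D).
\]
Then $\varphi(a)\ne0$. The algebra generated by the $a_t$ contains every $\N_{tE_0}$. By Lemma \ref{Lem:overlap} and the connectedness of the Cayley graph of $D$, it equals $\N$.

If $\xi\in\ZZ^D$ has $E$-sparse support, then $V(\xi)=\bigotimes_{t\in\supp\xi}\Ad(a_t^{\xi(t)})$ is a well-defined $\varphi$-preserving automorphism of $\P$. We have $\sigma_gV(\xi)\sigma_g^{-1}=V(g\cdot\xi)$. Moreover, $V(\xi)V(\xi')=V(\xi+\xi')$ whenever $\supp\xi\cup\supp\xi'$ is $E$-sparse.

Choose $\ell\ge2$ such that $x$ and all relators of a finite presentation of $\Gamma$ over $Y$ have length at most $\ell$. We count the words $yy^{-1}$ among the relators. Take $c$, $T$ and $t_0$ from Proposition \ref{Prop:sparse}, and define
\[
\alpha_y=V(c(y))\circ\sigma_y\quad(y\in Y),\qquad b=a_{t_0}.
\]
For a word $y_1\dots y_n$ with prefixes $g_k=y_1\cdots y_k$, we have
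\begin{equation}\label{Eq:word}
\alpha_{y_1}\circ\dots\circ\alpha_{y_n}=V(g_0\cdot c(y_1))\circ\dots\circ V(g_{n-1}\cdot c(y_n))\circ\sigma_{g_n}.
\end{equation}
If the supports of all $g_{k-1}\cdot c(y_k)$ lie in one $E$-sparse set, then the right-hand side equals $V(c(g_n))\circ\sigma_{g_n}$. By Proposition \ref{Prop:sparse}(b) and (d), this applies to all words of length at most $\ell$. Applied to the relators, it shows that $\alpha$ extends to an action of $\Gamma$. Applied to $x$, it gives (a).

It also applies to words in the generators of $P_i$, since the supports then lie in $P_iT$. Thus, for $g\in P_i$, we have $\alpha_g=V(c(g))\circ\sigma_g$ with $\supp c(g)\subset P_iT$. Partition $D$ into the blocks $tE$, $t\in P_iT$, and the remaining singletons. The group $P_i$ permutes the blocks freely, and $\alpha_g(\P_0^I)=\P_0^{gI}$ for each block $I$. Let $I_0$ be the union of one block from each orbit. Then $(\P,\varphi)$ is the tensor product of the algebras $\alpha_g(\P_0^{I_0})$, $g\in P_i$. This proves (b).

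To prove (c), let $Z$ be the abelian group generated by the $a_{t'}$, $t'\in T$. Fix $t\in D$ and put $\mathcal X_t=\{za_tz^*\mid z\in Z\}$. Only generators with $t'\in tEE^{-1}$ can fail to commute with $a_t$, so $\mathcal X_t\subset\N_{tEE^{-1}E}$. Apply \eqref{Eq:word} to the geodesic word $\s(t)$. On $\N_{tEE^{-1}E}$, each factor $V(\xi)$ of the right-hand side acts as conjugation by the product of the $a_{t'}^{\xi(t')}$ over $t'\in t(EE^{-1})^2$. By Proposition \ref{Prop:sparse}(c), this product belongs to $Z$. Hence each factor preserves $\mathcal X_t$, and
\[
\alpha_{\s(t)}(a)\in\mathcal X_t .
\]
For $t\in T$, this says that $\alpha_{\s(t)}(a)=a_t$. In particular, $a$ and $b$ have the same orbit. The algebra generated by this orbit contains $Z$ and a $Z$-conjugate of every $a_t$. So it contains all the $a_t$, and (c) follows.
\end{proof}

\section{Outer automorphism groups and fundamental groups}\label{Sec:Out}

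\subsection{The factors and their symmetries}

Let $Q$ and $m$ be as in Theorem \ref{Thm:Main}, and let $\Lambda=m(Q)$. We use the groups of Proposition \ref{Prop:groups} and the action of Theorem \ref{Thm:action}. View $m$ as a homomorphism on $\wt G$ that is trivial on $G$. Using a set of coset representatives, extend it to a map $\mu\colon\wh G\to\Lambda$ such that $\mu(kg)=m(k)\mu(g)$ for $k\in\wt G$ and $g\in\wh G$.

For $0<s\le1$, let $\nu_s$ be the normalized length measure on the arc $\{e^{i\pi t}\mid |t|\le s\}\subset\mathbb T$. Put
\[
X_s=(\mathbb T,\nu_s)^J,\qquad\A_s={\rm L}^\infty(X_s),\qquad\Q_s=\N\ot\A_s .
\]
By Proposition \ref{Prop:groups}(e), the action $\wt B\curvearrowright X_s$ is essentially free and the action $G_0\curvearrowright X_s$ is weakly mixing. Let $\beta$ be the action of $\wt G$ on $\P\ot\A_s$ given by $\alpha\circ\psi$ on $\P$ and by the shift on $\A_s$. For $g\in\wt G$, let $\zeta_g\in\A_s$ be the coordinate function at $\bar gR\in J$. For $g\in\wh G\setminus\wt G$, let $\zeta_g=1$.

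Define a homomorphism $\rho_s\colon\wh F\to\U(\Q_s)$ on the free basis of $\wh F$ by
\begin{equation}\label{Eq:rho}
\rho_s(gxg^{-1})=\mu(g)^{i\kappa}\,\alpha_{\psi(g)}(b)\otimes\zeta_g .
\end{equation}
Theorem \ref{Thm:action}(a) gives
\begin{equation}\label{Eq:inner}
\beta_n=\Ad(\rho_s(n))\circ\gamma^{\e(n)}\qquad(n\in\wh F),
\end{equation}
first for basis elements and then for all $n$. Writing an arbitrary $g\in\wh G$ as $nt$, with $n\in\wh F$ and $t$ in the transversal, we deduce from \eqref{Eq:inner} that \eqref{Eq:rho} holds for all $g\in\wh G$. Consequently,
\begin{equation}\label{Eq:equiv}
\beta_k(\rho_s(n))=m(k)^{-i\kappa\e(n)}\rho_s(knk^{-1})\qquad(k\in\wt G,\ n\in\wh F).
\end{equation}

Since $\gamma$ is trivial on $\N$ and $m$ is trivial on $G$, formulas \eqref{Eq:inner} and \eqref{Eq:equiv} show that $\beta$, $\rho_s$ and a section $B\to G$ define a cocycle action of $B$ on $\Q_s$. We let
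\[
\M_s=\Q_s\rtimes B .
\]
Thus $\M_s$ is generated by $\Q_s$ and a unitary representation $(u_g)_{g\in G}$ such that
\begin{equation}\label{Eq:rel}
u_gyu_g^*=\beta_g(y)\ \ (y\in\Q_s),\qquad u_n=\rho_s(n)\ \ (n\in\wh F),\qquad E_{\Q_s}(u_g)=0\ \ (g\notin\wh F).
\end{equation}
As $B\curvearrowright X_s$ is free and ergodic, $\M_s$ is a II$_1$ factor, $\A_s'\cap\M_s=\Q_s$, and $\Q_s'\cap\M_s=\A_s$.

\begin{lem}\label{Lem:gen}
The unitaries $u_g$, $g\in G$, generate $\M_s$.
\end{lem}

\begin{proof}
The set $\wh G\setminus\wt G$ is a non-empty union of cosets of $\Gamma$, so $\psi$ maps it onto $\Gamma$. By Theorem \ref{Thm:action}(c), the unitaries \eqref{Eq:rho} with $g\notin\wt G$ generate $\N$. Those with $g\in\wt G$ then give all the coordinate functions on $X_s$.
\end{proof}

Let $v\in\P^\infty$ be a unitary of degree $\lambda$. Then $g\mapsto v\beta_g(v^*)$ is a $1$-cocycle with values in $\N^\infty$, and \eqref{Eq:inner} gives
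\begin{equation}\label{Eq:twist}
v\beta_n(v^*)\rho_s(n)=\lambda^{-i\kappa\e(n)}\,v\rho_s(n)v^*\qquad(n\in\wh F).
\end{equation}

\begin{prop}\label{Prop:inj}
For every $k\in\wt G$ and every unitary $v\in\P^\infty$ of degree $m(k)$, the formulas
\[
\theta_{k,v}(y)=v\beta_k(y)v^*\quad(y\in\Q_s^\infty),\qquad
\theta_{k,v}(u_g)=v\beta_{kgk^{-1}}(v^*)\,u_{kgk^{-1}}\quad(g\in G)
\]
define an automorphism of $\M_s^\infty$ with $\Mod(\theta_{k,v})=m(k)$. Sending $kG$ to the class of $\theta_{k,v}$ gives an injective homomorphism $\Theta_s\colon Q\to\Out(\M_s^\infty)$.
\end{prop}

\begin{proof}
The first formula defines an automorphism of $\Q_s^\infty$ that multiplies the trace by $m(k)$. The second defines a representation of $G$. Together they preserve the first and third relations in \eqref{Eq:rel}. They preserve the second relation by \eqref{Eq:equiv} and \eqref{Eq:twist}, because $\lambda=m(k)$. Hence they define an automorphism of $\M_s^\infty$.

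A direct computation gives $\theta_{k,v}\circ\theta_{k',v'}=\theta_{kk',v\beta_k(v')}$. If $k\in G$, then $v\in\N^\infty$ and $\theta_{k,v}=\Ad(vu_k)$. So $\Theta_s$ is a well-defined homomorphism. If $\theta_{k,v}$ is inner, then the transformation of $X_s$ given by $\bar k$ belongs to the full group of $B\curvearrowright X_s$. Since $\wt B$ acts freely, $k\in G$.
\end{proof}

\subsection{Computations of outer automorphism groups}

\begin{thm}\label{Thm:rigid}
Let $r,s\in(0,1]$ and let $\theta\colon\M_r^\infty\to\M_s^\infty$ be an isomorphism. Then $r=s$, and the class of $\theta$ belongs to $\Theta_s(Q)$.
\end{thm}

\begin{proof}
We are free to compose $\theta$ with inner automorphisms and with the automorphisms $\theta_{k,v}$. We do so in three steps.

\begin{claim}\label{Cl:1}
We may assume that $\theta(\A_r)=\A_s$, and that $\theta|_{\A_r}$ is $\delta$-equivariant for some $\delta\in\Aut(B)$.
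\end{claim}

Choose projections $p\in\A_r$ and $q\in\A_s$, different from $0$ and $1$, such that $\theta(pe_{11})$ and $qe_{11}$ have the same trace. After an inner perturbation, $\theta(pe_{ij})=qe_{ij}$ for all $i,j$. Then $\theta$ maps $p\M_rp$ onto $q\M_sq$. The subalgebra $\Q_rp\subset p\M_rp$ is amenable and regular, and its relative commutant is its center $\A_rp$. The same holds for $\Q_sq\subset q\M_sq$. Apply Theorem \ref{Thm:VV} on both sides, and use ergodicity to cut the target algebras by $q$ and $p$. We find that $\theta(\Q_rp)$ and $\Q_sq$ intertwine into each other inside $q\M_sq$. Hence so do their relative commutants $\theta(\A_rp)$ and $\A_sq$. Each of these is regular and is the center of its own relative commutant.

Lemma \ref{Lem:abelian} gives non-zero projections $e\in\A_r$ and $f\in\A_s$, and $v\in\M_s^\infty$, such that $vv^*=\theta(e)$, $v^*v=f$ and $v^*\theta(\A_r)v=\A_sf$. The normalizer of $\A_re$ in $e\M_r^\infty e$ induces exactly the full group of the orbit relation restricted to $e$, and likewise for $f$. So $\Ad(v^*)\circ\theta$ induces a stable orbit equivalence from $B\curvearrowright X_r$ to $B\curvearrowright X_s$. Theorem \ref{Thm:Popa}(b) gives $\delta\in\Aut(B)$ and a $\delta$-equivariant isomorphism $\Phi\colon\A_r\to\A_s$. After multiplying $v$ on the right by a partial isometry normalizing $\A_s$, we have
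\[
vv^*=\theta(e),\qquad v^*v=\Phi(e),\qquad \theta(a)v=v\Phi(a)\quad(a\in\A_r).
\]
If $g,h\in G$ and $\bar h=\delta(\bar g)$, then $\theta(u_g)vu_h^*$ satisfies the same relations with $\beta_g(e)$ in place of $e$. By ergodicity, we can cut these partial isometries by projections of $\A_s$ and add them up to a unitary $u$ with $\theta(a)u=u\Phi(a)$ for all $a\in\A_r$. This proves Claim \ref{Cl:1}.

\begin{claim}\label{Cl:2}
We may further assume that $\theta(u_g)=w_gu_g$ for a $1$-cocycle $w\colon G\to\U(\Q_s^\infty)$.
\end{claim}

The group $R$ fixes a point of $J$, so it is not ergodic on $X_r$. Hence $\delta(R)$ is not ergodic on $X_s$, and it must have a finite orbit in $J$. By Proposition \ref{Prop:groups}(e), $\delta$ is conjugation by $\bar k$ for some $k\in\wt G$. Composing $\theta$ with some $\theta_{k,v}^{-1}$, we may assume that $\delta$ is the identity. Then $\theta(u_g)u_g^*$ lies in $\A_s'\cap\M_s^\infty=\Q_s^\infty$. This proves Claim \ref{Cl:2}. Note also that $\theta(\Q_r^\infty)=\Q_s^\infty$.

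\begin{claim}\label{Cl:3}
We may further assume that $\theta(\N^\infty)=\N^\infty$, that $w_g=1$ for $g\in G_0$, and that $w_g\in\N^\infty$ for $g\in\Gamma$.
\end{claim}

The matrix units $f_{ij}=\theta(e_{ij})\in\N^\infty\ot\A_s$ commute with $w_gu_g$. So the fiberwise trace of $f_{11}$ is a $G$-invariant function on $X_s$, and hence is constant. Conjugating by a unitary of $\Q_s^\infty$, we may assume that all $f_{ij}$ lie in $\N^\infty$. Their commutant $\N_*$ in $\N^\infty$ is a finite factor, and $\theta(\Q_r)=\N_*\ot\A_s$.

The group $G_0$ acts trivially on $\N^\infty$. So $w_g\in\N_*\ot\A_s$ for $g\in G_0$. By Theorem \ref{Thm:Popa}(a), after conjugating by a unitary of $\N_*\ot\A_s$, we have $w_g\in\N_*$ for $g\in G_0$. The elements of $\theta(\N)$ are fixed by $\Ad(w_g)\otimes\beta_g$ for $g\in G_0$, so they lie in $\N_*$ by weak mixing. As $\theta(\N)$ and $\A_s$ generate $\N_*\ot\A_s$, we get $\theta(\N)=\N_*$, and thus $\theta(\N^\infty)=\N^\infty$. It follows that $w_g$ is central in $\N_*$ for $g\in G_0$. So $w|_{G_0}$ is a character, which is trivial because $G_0$ is perfect. Finally, for $g\in\Gamma$ and $h\in G_0$, we have
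\[
\beta_h(w_g)=w_{hg}=w_g\beta_g(w_{g^{-1}hg})=w_g .
\]
By ergodicity of $G_0\curvearrowright X_s$, we get $w_g\in\N^\infty$. This proves Claim \ref{Cl:3}.

\medskip
We now have $\theta\circ\alpha_g=\Ad(w_g)\circ\alpha_g\circ\theta$ on $\N^\infty$ for all $g\in\Gamma$. By Theorem \ref{Thm:action}(b), Lemma \ref{Lem:CS} applies to $P_1$ and to $P_2$. Let $v$ and $v'$ be the resulting unitaries. The element $v^*v'$ commutes with $B(\ell^2)$, so it lies in $\P$. It is an eigenvector for the mixing action of the infinite group $P_1\cap P_2$, and hence is a scalar. Since $P_1$ and $P_2$ generate $\Gamma$, we conclude that $w_g\alpha_g(v)\in\mathbb Tv$ for all $g\in\Gamma$. The scalars form a character of the perfect group $\Gamma$, so they equal $1$. Therefore,
\[
\theta(u_g)=v\beta_g(v^*)u_g\qquad(g\in G).
\]

Let $\lambda$ be the degree of $v$. The automorphism $\Ad(v^*)\circ\theta$ of $\N^\infty$ fixes $B(\ell^2)$ pointwise, so it restricts to a trace preserving automorphism of $\N$. Take $n=gxg^{-1}$ with $g\notin\wt G$. By \eqref{Eq:rho}, $\rho_r(n)=\rho_s(n)$ is an element of $\N$ of non-zero trace. By \eqref{Eq:twist}, the automorphism multiplies it by $\lambda^{-i\kappa}$. Hence $\lambda^{i\kappa}=1$, and $\lambda=1$ by the choice of $\kappa$.

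Thus $v\in\N^\infty$, and $\Ad(v^*)\circ\theta$ is an isomorphism $\M_r^\infty\to\M_s^\infty$ that fixes $B(\ell^2)$ pointwise and sends each $u_g$ to $u_g$. The trace of $u_x$ in $\M_s$ is $\varphi(b)\sin(\pi s)/(\pi s)$, which is an injective function of $s\in(0,1]$. So $r=s$, and $\Ad(v^*)\circ\theta$ is the identity by Lemma \ref{Lem:gen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Part (a) is Lemma \ref{Lem:gen}. Parts (b) and (c) follow from Proposition \ref{Prop:inj}, Theorem \ref{Thm:rigid} and \eqref{Eq:ses}. Suppose that $m$ is trivial and $s=1$. Then $\P=\mathbb C$, $b=1$, and $\nu_1$ is the Haar measure, so $\rho_1$ takes values in the group of characters of $\mathbb T^J$. By \eqref{Eq:rel}, every non-trivial element of the group $W=\{u_g\mid g\in G\}$ has trace zero. Since $W$ generates $\M_1$, we have $\M_1={\rm L}(W)$. The group $W$ is ICC because $\M_1$ is a factor. This proves (d).
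\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:pair}]
Apply Theorem \ref{Thm:Main} to the projection $m\colon Q_0\times\Lambda\to\Lambda$.
\end{proof}

\begin{thebibliography}{CDHK20}

\bibitem[AP]{AP} C. Anantharaman, S. Popa, \emph{An introduction to {\rm II}$_1$ factors}, book manuscript.

\bibitem[BF92]{BF92} M. Bestvina, M. Feighn, A combination theorem for negatively curved groups, \emph{J. Differential Geom.} \textbf{35} (1992).

\bibitem[BH]{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CDHK20]{CDHK20} I. Chifan, S. Das, C. Houdayer, K. Khan, Examples of property (T) II$_1$ factors with trivial fundamental group, \emph{Amer. J. Math.} \textbf{146} (2024).

\bibitem[CDI22]{CDI22} I. Chifan, D. Drimbe, A. Ioana, Embedding universality for II$_1$ factors with property (T), arXiv:2205.07442.

\bibitem[CIOS1]{CIOS1} I. Chifan, A. Ioana, D. Osin, B. Sun, Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity, \emph{Ann. of Math.} \textbf{198} (2023).

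\bibitem[CIOS2]{CIOS2} I. Chifan, A. Ioana, D. Osin, B. Sun, Wreath-like products of groups and their von Neumann algebras II: Outer automorphisms, arXiv:2304.07457.

\bibitem[Co80]{Co80} A. Connes, A factor of type II$_1$ with countable fundamental group, \emph{J. Operator Theory} \textbf{4} (1980).

\bibitem[Co94]{Co94} A. Connes, \emph{Noncommutative geometry}, Academic Press, 1994.

\bibitem[CJ85]{CJ85} A. Connes, V. Jones, Property T for von Neumann algebras, \emph{Bull. London Math. Soc.} \textbf{17} (1985).

\bibitem[CS75]{CS75} A. Connes, E. St{\o}rmer, Entropy for automorphisms of II$_1$ von Neumann algebras, \emph{Acta Math.} \textbf{134} (1975).

\bibitem[De10]{De10} S. Deprez, Explicit examples of equivalence relations and factors with prescribed fundamental group and outer automorphism group, arXiv:1010.3612.

\bibitem[Dr09]{Dr09} C. Dru\c tu, Relatively hyperbolic groups: geometry and quasi-isometric invariance, \emph{Comment. Math. Helv.} \textbf{84} (2009).

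\bibitem[Io12]{Io12} A. Ioana, Cartan subalgebras of amalgamated free product II$_1$ factors, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{48} (2015).

\bibitem[IPP05]{IPP05} A. Ioana, J. Peterson, S. Popa, Amalgamated free products of weakly rigid factors and calculation of their symmetry groups, \emph{Acta Math.} \textbf{200} (2008).

\bibitem[KS96]{KS96} I. Kapovich, H. Short, Greenberg's theorem for quasiconvex subgroups of word hyperbolic groups, \emph{Canad. J. Math.} \textbf{48} (1996).

\bibitem[Mi05]{Mi05} A. Minasyan, On residualizing homomorphisms preserving quasiconvexity, \emph{Comm. Algebra} \textbf{33} (2005); arXiv:math/0406126.

\bibitem[Os07]{Os07} D. Osin, Peripheral fillings of relatively hyperbolic groups, \emph{Invent. Math.} \textbf{167} (2007).

\bibitem[Os16]{Os16} D. Osin, Acylindrically hyperbolic groups, \emph{Trans. Amer. Math. Soc.} \textbf{368} (2016).

\bibitem[Po01]{Po01} S. Popa, Some rigidity results for non-commutative Bernoulli shifts, \emph{J. Funct. Anal.} \textbf{230} (2006).

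\bibitem[Po03]{Po03} S. Popa, Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I, \emph{Invent. Math.} \textbf{165} (2006).

\bibitem[Po05]{Po05} S. Popa, Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups, \emph{Invent. Math.} \textbf{170} (2007).

\bibitem[Po06]{Po06} S. Popa, Deformation and rigidity for group actions and von Neumann algebras, \emph{Proceedings of the ICM (Madrid, 2006)}, Vol.~I, Eur. Math. Soc., 2007.

\bibitem[PV12]{PV12} S. Popa, S. Vaes, Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups, \emph{J. Reine Angew. Math.} \textbf{694} (2014).

\bibitem[Su26]{Su26} Y. Suzuki, Examples of property (T) II$_1$ factors with nontrivial fundamental groups, arXiv:2612.11177.

\bibitem[Va08]{Va08} S. Vaes, Explicit computations of all finite index bimodules for a family of II$_1$ factors, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{41} (2008).

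\bibitem[VV14]{VV14} S. Vaes, P. Verraedt, Classification of type III Bernoulli crossed products, \emph{Adv. Math.} \textbf{281} (2015); arXiv:1408.6414.

\end{thebibliography}

\end{document}
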